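\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\DeclareMathOperator{\Sim}{Sim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}

\begin{document}

\title[Paley's inequality and similarity constants]
{Paley's inequality and the similarity constant of polynomially bounded matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article studies the finite dimensional form of Halmos's similarity problem. Bourgain proved that a polynomially bounded $n$ by $n$ matrix is similar to a contraction with condition number $O(\log n)$, and Pisier gave examples which require $\sqrt{\log n}$. We show that Bourgain's estimate is optimal up to a factor $C^{\log^*n}$, even for nilpotent matrices whose polynomial bound is a fixed number arbitrarily close to $1$. The construction combines a column and a row version of a weighted Paley inequality.
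\end{abstract}

\maketitle

\section*{Introduction}

Let $\D$ be the open unit disc. For a contraction $T$ on a Hilbert space, von Neumann's inequality gives $\|f(T)\|\leq\|f\|_\infty$ for every polynomial $f$, where $\|f\|_\infty=\sup_\D|f|$. An operator $T$ is called $M$-polynomially bounded if
$$\|f(T)\|\leq M\|f\|_\infty$$
for every polynomial $f$. Halmos (\cite{Ha70}) asked whether such an operator must be similar to a contraction, that is, whether
$$\Sim(T)=\inf\{\|V\|\|V^{-1}\|;\ \|VTV^{-1}\|\leq1\}$$
must be finite. For a polynomial $P=\sum_kP_kz^k$ with matrix coefficients, put $P(T)=\sum_kP_k\otimes T^k$. Sz.-Nagy's dilation theorem implies
\begin{equation}\label{vN}
\|P(T)\|\leq\Sim(T)\|P\|_\infty,
\end{equation}
and Paulsen (\cite{Pa84}) showed that $\Sim(T)$ is the best constant here.

The quantitative form of the problem is to find the growth in $n$ of
$$\Sim(n,M)=\sup\{\Sim(T);\ T\text{ is an $M$-polynomially bounded $n$ by $n$ matrix}\}.$$
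Bourgain (\cite{Bo86}) proved that
\begin{equation}\label{Bourgain}
\Sim(n,M)\leq CM^4\log(n+1).
\end{equation}
Pisier (\cite{Pi97}, see also \cite{DP97}) answered Halmos's question in the negative. His construction gives, for each $M>1$,
$$\Sim(n,M)\geq c(M)\sqrt{\log n}.$$
To our knowledge, neither estimate has been improved since, and the correct power of $\log n$ has remained open.

In this article, we show that the correct power is $1$. Let $\log^*n$ be the number of times the logarithm has to be applied to $n$ to reach a value at most $1$.

\begin{theorem}\label{theorem1}
There is an absolute constant $c>0$ with the following property. Let $M>1$, $n\geq3$ and $c_M=c(1-1/M)^2$. Then there exist a nilpotent $M$-polynomially bounded $n$ by $n$ matrix $T$, and a polynomial $P$ of degree less than $n$ with matrix coefficients of size at most $(\log n)^9$, such that
$$\|P\|_\infty\leq1,\qquad\|P(T)\|\geq c_M^{\,\log^*n}\log n.$$
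\end{theorem}

Together with (\ref{vN}) and (\ref{Bourgain}), this gives the following.

\begin{theorem}\label{theorem2}
For all $M>1$ and $n\geq3$,
$$c_M^{\,\log^*n}\log n\leq\Sim(n,M)\leq CM^4\log n.$$
In particular, $\Sim(n,M)=(\log n)^{1-o(1)}$ for each fixed $M>1$.
\end{theorem}

So Bourgain's $\log n$ cannot even be replaced by $\log n/\log\log\cdots\log n$, for any fixed number of logarithms. We do not decide whether the factor $c_M^{\log^*n}$ can be removed.

The method has a parallel in the noncommutative Paley inequality of Lust-Piquard and Pisier (\cite{LP91}), in the form given by Chuah, Han, Liu and Mei (\cite{CHLM}). There, each lacunary coefficient of a product of two analytic functions is cut into two sums. One sum is estimated in the column norm and the other in the row norm, and lacunarity makes the scales add in $\ell^2$. Here, a column part and a row part form two different blocks $\delta,\delta'$ of a triangular representation of the disc algebra. The corner $\Gamma$ of this representation satisfies
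$$\Gamma(fg)=\Gamma(f)g(S)+\delta'(f)\delta(g)+f(S^*)\Gamma(g),$$
where $S$ is the shift. With $R$ lacunary scales, a weighted Paley inequality bounds all three blocks on scalar functions, independently of $R$. On matrix valued functions, $\delta$ and $\delta'$ each contribute a factor $\sqrt R$, so $\Gamma$ reaches $R$. Pisier's example has one off-diagonal block and gains $\sqrt R$ only once.

Two ideas are borrowed. The first is the failure of dimension free Carleson embeddings with matrix weights (see \cite{NPTV02}), which is what makes $\delta$ and $\delta'$ large. The second is the use of random projections that every fixed vector sees as almost uniform, familiar from Dvoretzky's theorem and from \cite{HLSW}.

One step of the construction gives $\log n/\log\log n$. It spends about $\log R$ dyadic scales between two consecutive lacunary scales. We fill these gaps with copies of a smaller example, and the iteration produces $\log^*n$.

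\section{Matrix spaces and triangular systems}

The letters $C,c$ stand for positive absolute constants which may change from line to line. We write $\M_m$ for the $m$ by $m$ matrices, $e_{ab}$ for matrix units, and $\tau$ for the normalized trace on any matrix algebra. For an operator $V$ from $\C^m$ to a Hilbert space, put $\|V\|_\tau=\tau(V^*V)^{1/2}$. Then $\|V\|\leq\sqrt m\|V\|_\tau$.

The disc algebra is denoted by $A(\D)$. The norm of $H^2$, with scalar or Hilbert space values, is denoted by $\|\cdot\|_2$. For $h\in H^2(\C^m)$ we put $h^\#(z)=\overline{h(\bar z)}$, coordinatewise.

\subsection{Random copies of a matrix algebra}

We need the concentration inequality for products of spheres (\cite{Le01}, Chapter 5). Equip a finite product of unit spheres of $\C^m$, $m\geq2$, with the uniform measure and the Euclidean distance. Then every real $1$-Lipschitz function $\varphi$ satisfies
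\begin{equation}\label{conc}
\mathbb P(|\varphi-\E\varphi|>t)\leq2e^{-cmt^2},
\end{equation}
where $c$ does not depend on the number of factors. The next lemma is a finite dimensional model of Voiculescu's inequality for free products (\cite{Vo98}).

\begin{lemma}\label{random}
Let $p,N\geq2$ and $d=Np$, and let $e,e'\in\M_p$ be projections with $\tau(e),\tau(e')\leq1/R$. There are unitaries $U_1,\dots,U_N\in\M_p\otimes\M_d$ such that the maps $\pi_i(x)=U_i^*(x\otimes1)U_i$ satisfy
\begin{equation}\label{free1}
\Big\|\sum_i\big(\pi_i(x_i)-\tau(x_i)1\big)\Big\|\leq C\Big(\sum_i\|x_i\|^2\Big)^{\frac12}
\end{equation}
for all $x_1,\dots,x_N\in\M_p$, and
\begin{equation}\label{free2}
\Big\|\sum_{i\in I}\pi_i(e)\Big\|\leq C,\qquad\Big\|\sum_{i\in I}\pi_i(e')\Big\|\leq C
\end{equation}
for every set $I$ of at most $R$ indices.
\end{lemma}

\begin{proof}
Put $m=pd=Np^2$ and take independent Haar unitaries. For a unit vector $\xi\in\C^m$, the vectors $U_i\xi$ are independent and uniform on the sphere. Fix a $\frac14$-net $\mathcal N$ of the sphere with at most $81^m$ points. Every Hermitian $y$ satisfies $\|y\|\leq2\max_{\xi\in\mathcal N}|\langle y\xi,\xi\rangle|$.

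It is enough to prove (\ref{free1}) for Hermitian $x_i$. The Hermitian tuples $x=(x_i)$, with the norm $(\sum\|x_i\|^2)^{1/2}$, form a real normed space of dimension $m$. Its unit ball has a $\frac12$-net $\mathcal N'$ with at most $5^m$ points. Let $Z(x)$ be the operator on the left of (\ref{free1}). For $x\in\mathcal N'$ and $\xi\in\mathcal N$, the number $\langle Z(x)\xi,\xi\rangle$ is a $2$-Lipschitz function of $(U_i\xi)_i$ with mean zero. By (\ref{conc}), all these numbers have modulus at most $t$, except with probability $2\cdot405^me^{-cmt^2/4}$. In that case $\|Z(x)\|\leq4t$ on the unit ball.

For (\ref{free2}), note that $(\sum_{i\in I}\|(e\otimes1)U_i\xi\|^2)^{1/2}$ is a $1$-Lipschitz function of $(U_i\xi)_i$ with mean at most $(|I|\tau(e))^{1/2}\leq1$. The same holds for $e'$. There are at most $2^m$ sets $I$. So both norms in (\ref{free2}) are at most $2(1+t)^2$ for all $I$, except with probability $4\cdot162^me^{-cmt^2}$. A large absolute constant $t$ makes the two probabilities add up to less than $1$.
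\end{proof}

\subsection{Triangular systems}

Let $D\geq1$. A \emph{system of size $D$} consists of
\begin{itemize}
\item a Hilbert space $K=K_1\oplus\cdots\oplus K_s$ with $s\geq2$, and a unital homomorphism $u:A(\D)\to B(K)$;
\item isometries $\iota:\C^m\to K_1$ and $\iota':\C^m\to K_s$, with $m\leq D$;
\item an analytic function $G:\{|z|<1+1/D\}\to\M_m$ with $\|G(z)\|\leq1$.
\end{itemize}
We require the following for all $f\in A(\D)$.
\begin{itemize}
\item[(S1)] The block matrix of $u(f)$ is lower triangular, and each block has norm at most $\|f\|_\infty$.
\item[(S2)] $\|u(f)\iota\|\leq2\|f\|_\infty$ and $\|u(f)^*\iota'\|\leq2\|f\|_\infty$.
\item[(S3)] $\|u(f)\iota\|_\tau\leq2\|f\|_2$ and $\|u(f)^*\iota'\|_\tau\leq2\|f\|_2$.
\end{itemize}
We call $s$ the \emph{length} and $m$ the \emph{rank} of the system. Its corner is
$$\Phi(f)=\iota'^*u(f)\iota\in\M_m.$$
Note that $\Phi(1)=0$ and $\|\Phi(f)\|\leq\|f\|_\infty$. A linear map $\Phi:A(\D)\to\M_m$ is paired with $\M_m$-valued functions by the linear extension of
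$$\langle\Phi,f\cdot x\rangle=\tau(\Phi(f)x),\qquad f\in A(\D),\ x\in\M_m.$$
The \emph{gain} of the system is $|\langle\Phi,G\rangle|$.

A system of size $D$ is also a system of every larger size. The simplest one is
\begin{equation}\label{base}
u(f)=\begin{pmatrix}f(0)&0\\f'(0)&f(0)\end{pmatrix},\qquad G(z)=\frac z2,
\end{equation}
on $K=\C\oplus\C$. It has size $1$, length $2$, rank $1$ and gain $\frac12$.

\section{A weighted Paley inequality}\label{secPaley}

Fix an integer $R\geq7$ and put
$$B=R^4,\qquad L_j=R^{5j},\qquad N_j=BL_j,\qquad a_j=1-\frac1{N_j},\qquad r=1-\frac1{4R}.$$
Thus $RN_j=L_{j+1}$. A \emph{vertex} of level $j$ is a pair $\mu=(j,\eta)$ with $1\leq j\leq R$ and $\eta^{L_j}=1$. It has the weight and the position
$$\omega_\mu=\frac1{L_j},\qquad\la_\mu=\Big(1-\frac1{L_j}\Big)\eta.$$
Its \emph{children} are the triples $\nu=(j,\eta,w)$ with $w=0,\dots,B-1$. For such a child we put
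$$\omega_\nu=\frac1{N_j},\qquad\la_\nu=\la_\mu,\qquad\zeta_\nu=\eta e^{2\pi iw/N_j},$$
$$\psi_\nu(z)=\zeta_\nu\frac{z+a_j}{1+a_jz},\qquad\phi_\nu(z)=\psi_\nu(rz).$$
The letter $\mu$ always denotes a vertex and $\nu$ a child. We write $|\nu|=j$ for the level, and $\E_\mu$ for the average over the $B$ children of $\mu$. For $|\nu|=j$, the points $\zeta_\nu$ run once through the $N_j$-th roots of unity. Hence $\sum_\nu\omega_\nu=R$.

In place of a lacunary Fourier coefficient we use the local oscillation
$$d_\nu h=h\circ\phi_\nu-h(\la_\nu).$$

\begin{lemma}\label{Poisson}
Let $0\leq b\leq1-\frac1{2N}$. Then, for all real $t$,
\begin{equation}\label{Psum}
\frac1N\sum_{\zeta^N=1}\frac{1-b^2}{|1-b\bar\zeta e^{it}|^2}\leq6.
\end{equation}
If $\chi_\zeta:\D\to\D$ are analytic, possibly constant, with $\chi_\zeta(0)=b\zeta$, then for $h\in H^2$,
\begin{equation}\label{subord}
\frac1N\sum_{\zeta^N=1}\|h\circ\chi_\zeta\|_2^2\leq6\|h\|_2^2.
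\end{equation}
\end{lemma}

\begin{proof}
By the Fourier expansion of the Poisson kernel, the left side of (\ref{Psum}) equals
$$\frac{1-b^{2N}}{|1-b^Ne^{iNt}|^2}\leq\frac2{1-e^{-1/2}}<6.$$
The Poisson integral of $|h|^2$ is a harmonic majorant of $|h|^2$. So $\|h\circ\chi_\zeta\|_2^2$ is at most its value at $b\zeta$, and (\ref{subord}) follows.
\end{proof}

In particular, for $g\in H^2(\C^m)$,
\begin{equation}\label{eval}
\sum_\mu\omega_\mu\|g(\la_\mu)\|^2\leq6R\|g\|_2^2.
\end{equation}
The next theorem removes the factor $R$ once the oscillation of a bounded function is inserted as a weight. For $f\in A(\D)$ and $g\in H^2(\C^m)$, set
$$\Lambda(f,g)=\Big(\sum_\nu\omega_\nu\|d_\nu f\|_2^2\,\|g(\la_\nu)\|^2\Big)^{\frac12}.$$

\begin{theorem}\label{Paley}
For $h,g\in H^2(\C^m)$ and $f\in A(\D)$,
\begin{align}
\sum_\nu\omega_\nu\|d_\nu h\|_2^2&\leq C\|h\|_2^2,\label{square}\\
\Lambda(f,g)&\leq C\|f\|_\infty\|g\|_2.\label{weighted}
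\end{align}
The constants do not depend on $R$ or $m$.
\end{theorem}

\begin{proof}
It is enough to prove (\ref{square}) for scalar $h$. Consider the seminorms
$$V_j(h)=\Big(\sum_{|\nu|=j}\omega_\nu\|d_\nu h\|_2^2\Big)^{\frac12}.$$
Put $\rho_j=1-\frac1{8L_{j+1}}$. For $|\nu|=j$ and $z\in\D$,
$$|\phi_\nu(z)|<\frac{r+a_j}{1+ra_j}=1-\frac{(1-r)(1-a_j)}{1+ra_j}\leq\rho_j.$$
Since $\rho_j\geq1-\frac1{2N_j}$, we also have $a_j/\rho_j\leq1-\frac1{2N_j}$ and $(1-\frac1{L_j})/\rho_j\leq1-\frac1{2L_j}$. Apply (\ref{subord}) to $h(\rho_j\,\cdot)$, first with the maps $\phi_\nu/\rho_j$ and then with the constants $\la_\mu/\rho_j$. We get
\begin{equation}\label{middle}
V_j(h)\leq2\sqrt6\,\|h(\rho_j\,\cdot)\|_2\leq2\sqrt6\,\|h\|_2.
\end{equation}
If the spectrum of $h$ lies in $[L_{j+2},\infty)$, this gives $V_j(h)\leq C\|h\|_2/R$, because $\rho_j^{L_{j+2}}\leq e^{-R^5/8}$.

Next let $h$ be a polynomial of degree less than $L_{j-1}$. Write
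$$d_\nu h=\big(h\circ\phi_\nu-h(a_j\zeta_\nu)\big)+\big(h(a_j\zeta_\nu)-h(\la_\nu)\big).$$
The squared $H^2$ norm of the first term is at most $\|h\circ\psi_\nu\|_2^2-|h(a_j\zeta_\nu)|^2$. Here $\|h\circ\psi_\nu\|_2^2$ is the Poisson integral of $|h|^2$ at $a_j\zeta_\nu$. So this difference is a trigonometric polynomial in $\zeta_\nu$ of degree less than $N_j$. Its average over $|\nu|=j$ is
$$\sum_k|\hat h(k)|^2(1-a_j^{2k})\leq\frac{2L_{j-1}}{N_j}\|h\|_2^2.$$
For the second term, fix $w$ and put $\alpha=a_je^{2\pi iw/N_j}$ and $\beta=1-\frac1{L_j}$. Then $|\alpha-\beta|\leq8/L_j$. The average of $|h(\alpha\eta)-h(\beta\eta)|^2$ over $\eta^{L_j}=1$ is
$$\sum_k|\hat h(k)|^2|\alpha^k-\beta^k|^2\leq\Big(\frac{8L_{j-1}}{L_j}\Big)^2\|h\|_2^2.$$
Hence $V_j(h)\leq C\|h\|_2/R$ in this case too.

For general $h$, let $h_j$ be its part with spectrum in $[L_{j-1},L_{j+2})$. These two estimates and (\ref{middle}) give
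$$V_j(h)\leq C\|h_j\|_2+\frac CR\|h\|_2.$$
Each frequency belongs to at most three of the intervals, and there are $R$ levels. Summing the squares proves (\ref{square}).

For (\ref{weighted}), we split the oscillation of the product $fg$ into two terms,
$$d_\nu(fg)=(d_\nu f)\,g(\la_\nu)+(f\circ\phi_\nu)\,d_\nu g.$$
It follows that
$$\|d_\nu f\|_2\|g(\la_\nu)\|\leq\|d_\nu(fg)\|_2+\|f\|_\infty\|d_\nu g\|_2.$$
Now apply (\ref{square}) to $fg$ and to $g$.
\end{proof}

We will also need peak functions attached to the children.

\begin{lemma}\label{peak}
Let $|z|<1+R^{-6R}$. Then, for all $\nu$ and $j$,
$$|\psi_\nu^{-1}(z)|<r\Big(1+\frac1R\Big),\qquad\sum_{|\nu|=j}|1+\psi_\nu^{-1}(z)|^2\leq108.$$
\end{lemma}

\begin{proof}
Write $a=a_j$, $N=N_j$, $\zeta=\zeta_\nu$ and $\sigma=R^{-6R}$. Then $N\sigma\leq R^{4-R}\leq\frac1{49R}$, so $a|z|\leq1-\frac1{2N}$. From $\psi_\nu^{-1}(z)=(\bar\zeta z-a)/(1-a\bar\zeta z)$ we get
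$$|\psi_\nu^{-1}(z)|^2-1=\frac{(1-a^2)(|z|^2-1)}{|1-a\bar\zeta z|^2}\leq24N\sigma.$$
Thus $|\psi_\nu^{-1}(z)|<1+\frac1{2R}\leq r(1+\frac1R)$. Moreover,
$$|1+\psi_\nu^{-1}(z)|^2=\frac{(1-a)^2|1+\bar\zeta z|^2}{|1-a\bar\zeta z|^2}\leq\frac9{N^2|1-a\bar\zeta z|^2}.$$
By (\ref{Psum}) with $b=a|z|$, we have $\sum_\zeta|1-a\bar\zeta z|^{-2}\leq6N/(1-b^2)\leq12N^2$.
\end{proof}

\section{Proof of Theorem \ref{theorem1} -- the induction step}

\begin{prop}\label{step}
There is an absolute constant $c_0>0$ with the following property. Let $R\geq7$ be an integer, and suppose that there is a system of size $R$, length $s$ and gain $\gamma$. Then there is a system of size $R^{6R}$, length $s+2$, rank at most $R^9$ and gain at least $c_0R\gamma$.
\end{prop}

The proof occupies the next three subsections. Let $(K,u,\iota,\iota',G)$ be the given system, of rank $m\leq R$. We keep the notation of Section \ref{secPaley}.

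First we normalize the system. Multiplying $G$ by a unimodular constant, we may assume $\langle\Phi,G\rangle=\gamma$. For real $t$, replace $u$ by $f\mapsto u(f(e^{it}\,\cdot))$ and $G$ by $G(e^{-it}\,\cdot)$. This gives another system, for which $\langle\Phi,(1+rz)^2G\rangle$ becomes $\langle\Phi,(1+re^{it}z)^2G\rangle$. The mean of this number over $t$ is $\gamma$. So we may assume
\begin{equation}\label{rotated}
\operatorname{Re}\langle\Phi,(1+rz)^2G\rangle\geq\gamma.
\end{equation}

\subsection{The representation}

Apply Lemma \ref{random} with $\M_p=\M_R\otimes\M_m$, $e=e_{11}\otimes1$, $e'=e_{22}\otimes1$ and $N=RB$. We index the unitaries by the pairs $(j,w)$. They act on
$$\C^{\tilde m}=\C^R\otimes\C^m\otimes\C^d,\qquad\tilde m=R^5(Rm)^2\leq R^9.$$
For a child $\nu=(j,\eta,w)$, put $U_\nu=U_{(j,w)}$ and $\pi_\nu=\pi_{(j,w)}$. The children of one vertex have distinct indices $(j,w)$.

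Let $\eps_\nu=\pm1$ be signs, one for each child. They will be chosen at the end, and all estimates before then are uniform in them. Let $e_1^*,e_2^*$ be the first two coordinate functionals on $\C^R$. Define $W_\nu,W'_\nu:\C^{\tilde m}\to\C^m\otimes\C^d$ by
$$W_\nu=\sqrt R\,(e_1^*\otimes1)U_\nu,\qquad W'_\nu=\eps_\nu\sqrt R\,(e_2^*\otimes1)U_\nu.$$
From now on we omit the identity of $\C^d$ in tensor products. For $x\in\M_m$,
\begin{equation}\label{WxW}
\begin{gathered}
W_\nu^*xW_\nu=R\pi_\nu(e_{11}\otimes x),\qquad W_\nu'^*xW'_\nu=R\pi_\nu(e_{22}\otimes x),\\
W_\nu'^*xW_\nu=\eps_\nu R\pi_\nu(e_{21}\otimes x).
\end{gathered}
\end{equation}
These matrices have the traces $\tau(x)$, $\tau(x)$ and $0$. Since $R/\sqrt B=1/R$, inequality (\ref{free1}) gives, for every vertex $\mu$ and all $x_\nu\in\M_m$,
\begin{align}
\big\|\E_\mu W_\nu^*x_\nu W_\nu-\E_\mu\tau(x_\nu)1\big\|&\leq\frac CR\big(\E_\mu\|x_\nu\|^2\big)^{\frac12},\label{flat}\\
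\big\|\E_\mu W_\nu'^*x_\nu W_\nu\big\|&\leq\frac CR\big(\E_\mu\|x_\nu\|^2\big)^{\frac12}.\label{mixed}
\end{align}
Also (\ref{flat}) holds with $W'_\nu$ in place of $W_\nu$.

Let $\mathcal H=H^2(\C^{\tilde m})$, let $S$ be the shift on $\mathcal H$, and let $\kappa:\C^{\tilde m}\to\mathcal H$ be the embedding as constant functions. Note that $f(S)g=fg$ and $f(S^*)^*h=f^\#h$. Put
$$\mathcal K=\bigoplus_\nu K\otimes\C^d,\qquad v(f)=\bigoplus_\nu u(f\circ\phi_\nu).$$
Define $X,Y:\mathcal H\to\mathcal K$ by
$$(Xg)_\nu=\sqrt{\omega_\nu}\,\iota W_\nu g(\la_\nu),\qquad(Yh)_\nu=\sqrt{\omega_\nu}\,\iota'W'_\nu h(\bar\la_\nu).$$
We have $Y^*X=0$ because $\iota'^*\iota=0$. Hence, for $0<\theta\leq1$, the operator
$$Z=\begin{pmatrix}1&0&0\\\theta X&1&0\\0&-\theta Y^*&1\end{pmatrix}\quad\text{has the inverse}\quad\begin{pmatrix}1&0&0\\-\theta X&1&0\\0&\theta Y^*&1\end{pmatrix}$$
on $\mathcal H\oplus\mathcal K\oplus\mathcal H$. The new homomorphism is
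$$\tilde u(f)=Z^{-1}\big(f(S)\oplus v(f)\oplus f(S^*)\big)Z=\begin{pmatrix}f(S)&0&0\\\theta\delta(f)&v(f)&0\\\theta^2\Gamma(f)&\theta\delta'(f)&f(S^*)\end{pmatrix},$$
where
\begin{gather*}
\delta(f)=v(f)X-Xf(S),\qquad\delta'(f)=Y^*v(f)-f(S^*)Y^*,\\
\Gamma(f)=Y^*v(f)X.
\end{gather*}
The new isometries $\tilde\iota,\tilde\iota'$ are $\kappa$ into the first and the last copy of $\mathcal H$.

\subsection{The column and row estimates}

\begin{lemma}\label{blocks}
For all $f\in A(\D)$,
\begin{gather}
\|\delta(f)\|,\ \|\delta'(f)\|,\ \|\Gamma(f)\|\leq C\|f\|_\infty,\label{supblocks}\\
\|\delta(f)\kappa\|_\tau,\ \|\delta'(f)^*\kappa\|_\tau,\ \|\Gamma(f)\kappa\|,\ \|\Gamma(f)^*\kappa\|\leq C\|f\|_2.\label{L2blocks}
\end{gather}
\end{lemma}

\begin{proof}
We begin with the column block. By definition,
$$(\delta(f)g)_\nu=\sqrt{\omega_\nu}\,u(d_\nu f)\iota W_\nu g(\la_\nu).$$
Put $x_\nu=\iota^*u(d_\nu f)^*u(d_\nu f)\iota\in\M_m$. By (S2) and (S3),
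$$\|x_\nu\|\leq16\|f\|_\infty^2,\qquad\tau(x_\nu)\leq4\|d_\nu f\|_2^2.$$
Using (\ref{flat}), and then (\ref{weighted}) and (\ref{eval}), we obtain
\begin{align*}
\|\delta(f)g\|^2&=\sum_\mu\omega_\mu\big\langle(\E_\mu W_\nu^*x_\nu W_\nu)g(\la_\mu),g(\la_\mu)\big\rangle\\
&\leq4\Lambda(f,g)^2+\frac CR\|f\|_\infty^2\sum_\mu\omega_\mu\|g(\la_\mu)\|^2\leq C\|f\|_\infty^2\|g\|_2^2.
\end{align*}
By (\ref{WxW}) and (\ref{square}),
$$\|\delta(f)\kappa\|_\tau^2=\sum_\nu\omega_\nu\tau(W_\nu^*x_\nu W_\nu)=\sum_\nu\omega_\nu\tau(x_\nu)\leq C\|f\|_2^2.$$

For the row block, $f^\#(\bar\la)=\overline{f(\la)}$ gives
$$(\delta'(f)^*h)_\nu=\sqrt{\omega_\nu}\,u(d_\nu f)^*\iota'W'_\nu h(\bar\la_\nu).$$
Since $\|h(\bar\la)\|=\|h^\#(\la)\|$, the same computation applies. It uses $W'_\nu$, the function $h^\#$, and the second halves of (S2) and (S3).

We now turn to the corner. As $\Phi(1)=0$, we have $\Phi(f\circ\phi_\nu)=\Phi(d_\nu f)$. So
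$$\langle\Gamma(f)g,h\rangle=\sum_\mu\omega_\mu\big\langle(\E_\mu W_\nu'^*\Phi(d_\nu f)W_\nu)g(\la_\mu),h(\bar\la_\mu)\big\rangle.$$
By (S3) and $m\leq R$,
$$\|\Phi(d_\nu f)\|\leq\|u(d_\nu f)\iota\|\leq2\sqrt R\,\|d_\nu f\|_2.$$
Therefore (\ref{mixed}) gives
$$|\langle\Gamma(f)g,h\rangle|\leq\frac C{\sqrt R}\sum_\mu\omega_\mu\big(\E_\mu\|d_\nu f\|_2^2\big)^{\frac12}\|g(\la_\mu)\|\,\|h^\#(\la_\mu)\|.$$
Apply the Cauchy--Schwarz inequality and (\ref{eval}), attaching the middle factor to either $g$ or $h^\#$. We get
$$|\langle\Gamma(f)g,h\rangle|\leq C\min\big\{\Lambda(f,g)\|h\|_2,\ \|g\|_2\Lambda(f,h^\#)\big\}.$$
Now (\ref{weighted}) gives $\|\Gamma(f)\|\leq C\|f\|_\infty$. For a constant function $\xi$, (\ref{square}) gives $\Lambda(f,\xi)\leq C\|f\|_2\|\xi\|$. This proves the last two bounds in (\ref{L2blocks}).
\end{proof}

Fix an absolute constant $\theta\in(0,1]$ such that $\theta C\leq\frac12$, where $C$ is the constant of Lemma \ref{blocks}. Decompose $\mathcal K$ into the $s$ summands $\bigoplus_\nu K_i\otimes\C^d$. Then $v(f)$ is lower triangular, and its blocks have norm at most $\|f\|_\infty$. By (\ref{supblocks}), $\tilde u$ satisfies (S1) with $s+2$ summands. Next,
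\begin{align*}
\tilde u(f)\tilde\iota&=\big(f(S)\kappa,\ \theta\delta(f)\kappa,\ \theta^2\Gamma(f)\kappa\big),\\
\tilde u(f)^*\tilde\iota'&=\big(\theta^2\Gamma(f)^*\kappa,\ \theta\delta'(f)^*\kappa,\ f^\#(S)\kappa\big).
\end{align*}
Both $f(S)\kappa$ and $f^\#(S)\kappa$ have norm $\|f\|_2$. So (S2) and (S3) follow from Lemma \ref{blocks} and the triangle inequality.

\subsection{The test function}

For $|z|<1+R^{-6R}$, put
$$G_\nu(z)=(1+\psi_\nu^{-1}(z))^2\,G\big(\psi_\nu^{-1}(z)/r\big),\qquad F(z)=\sum_\nu\eps_\nu\pi_\nu\big(e_{12}\otimes G_\nu(z)\big).$$
By Lemma \ref{peak}, these functions are well defined and analytic. Also
\begin{equation}\label{pullback}
G_\nu\circ\phi_\nu(z)=(1+rz)^2G(z).
\end{equation}

We first bound $F$. Fix $z$ and put $t_\nu=|1+\psi_\nu^{-1}(z)|^2$, so that $\|G_\nu(z)\|\leq t_\nu$. For vectors $\xi,\xi'$,
$$|\langle F(z)\xi,\xi'\rangle|\leq\sum_\nu t_\nu\|\pi_\nu(e')\xi\|\,\|\pi_\nu(e)\xi'\|.$$
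By the Cauchy--Schwarz inequality,
$$\|F(z)\|\leq\Big\|\sum_\nu t_\nu\pi_\nu(e)\Big\|^{\frac12}\Big\|\sum_\nu t_\nu\pi_\nu(e')\Big\|^{\frac12}.$$
On each level the numbers $t_\nu$ add up to at most $108$. Hence $\sum_\nu t_\nu\pi_\nu(e)$ is dominated by $108$ times a convex combination of sums
$$\pi_{(1,w_1)}(e)+\cdots+\pi_{(R,w_R)}(e),$$
and similarly for $e'$. By (\ref{free2}), there is an absolute constant $C_1$ with $\|F(z)\|\leq C_1$. We take $\tilde G=F/C_1$. This completes a system of size $R^{6R}$.

It remains to estimate its gain. By (\ref{WxW}), the new corner is
$$\tilde\Phi(f)=\theta^2\kappa^*\Gamma(f)\kappa=\theta^2R\sum_\nu\eps_\nu\omega_\nu\pi_\nu\big(e_{21}\otimes\Phi(f\circ\phi_\nu)\big).$$
Thus
$$\langle\tilde\Phi,F\rangle=\sum_{\nu,\nu'}\eps_\nu\eps_{\nu'}q_{\nu\nu'},$$
where the numbers $q_{\nu\nu'}$ do not depend on the signs. Each $\pi_\nu$ is a trace preserving homomorphism, and $\tau(e_{21}e_{12})=1/R$ in $\M_R$. So (\ref{pullback}) gives
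$$q_{\nu\nu}=\theta^2\omega_\nu\langle\Phi,G_\nu\circ\phi_\nu\rangle=\theta^2\omega_\nu\langle\Phi,(1+rz)^2G\rangle.$$
Average over all choices of signs, and use (\ref{rotated}) and $\sum_\nu\omega_\nu=R$. For some choice,
$$\operatorname{Re}\langle\tilde\Phi,F\rangle\geq\sum_\nu\operatorname{Re}q_{\nu\nu}\geq\theta^2R\gamma.$$
This proves Proposition \ref{step} with $c_0=\theta^2/C_1$.\qed

\subsection{The iteration}

\begin{corollary}\label{iterate}
There is an absolute constant $c_1\in(0,1)$ such that, for every integer $D\geq2$, there is a system of size $D$ with length at most $2\log^*D$, rank at most $\max\{1,(\log D)^9\}$ and gain at least $c_1^{\log^*D}\log D$.
\end{corollary}

\begin{proof}
Let $c_1=\min\{c_0/12,\ 1/(84\log7)\}$. If $2\leq D<7^{42}$, the system (\ref{base}) works.

Otherwise, let $R\geq7$ be the largest integer with $R^{6R}\leq D$. Then $R\leq\log D$, so $\log^*R\leq\log^*D-1$. Also
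$$\log D<6(R+1)\log(R+1)\leq12R\log R.$$
By induction, the statement holds for $R$. Proposition \ref{step} then gives a system of size $D$, of length at most $2\log^*R+2\leq2\log^*D$, and of rank at most $R^9\leq(\log D)^9$. Its gain is at least
$$c_0\,c_1^{\log^*R}R\log R\geq\frac{c_0}{12}\,c_1^{\log^*D-1}\log D\geq c_1^{\log^*D}\log D.\qedhere$$
\end{proof}

\section{The case of $n$ by $n$ matrices}

The systems above act on infinite dimensional spaces, and (S1) only controls single blocks. The next lemma deals with both points.

\begin{lemma}\label{finite}
Suppose that there is a system of integer size $D$, length $s$, rank $m$ and gain $\gamma$. Let $M>1$ and $\beta=1-1/M$. Then there exist a nilpotent $M$-polynomially bounded operator $T$ on a space of dimension at most $2D^3$, and an $\M_m$-valued polynomial $P$ of degree less than $2D^2$, such that
$$\|P\|_\infty\leq2,\qquad\|P(T)\|\geq\beta^{s-1}(\gamma-1).$$
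\end{lemma}

\begin{proof}
Let $\Delta$ be multiplication by $\beta^i$ on $K_i$, and put $T_1=\Delta u(z)\Delta^{-1}$. By (S1), the $k$-th block subdiagonal of $f(T_1)$ has norm at most $\beta^k\|f\|_\infty$. Summing over $k\geq0$ shows that $T_1$ is $M$-polynomially bounded. Moreover,
$$\iota'^*T_1^k\iota=\beta^{s-1}\Phi(z^k).$$

Let $N=2D^2$, let $J$ be the nilpotent shift on $\C^N$, and put $T_2=T_1\otimes J$. If $U$ is a unitary dilation of $J$, then $f(T_2)$ is a compression of $f(T_1\otimes U)$. By the spectral theorem,
$$\|f(T_2)\|\leq\sup_{|\zeta|=1}\|f(\zeta T_1)\|\leq M\|f\|_\infty.$$
The unit vector $y=N^{-1/2}(1,\dots,1)$ satisfies $\langle J^ky,y\rangle=(1-k/N)_+$. Let $H$ be the span of the vectors $T_2^k(\iota\xi\otimes y)$ with $\xi\in\C^m$ and $k\geq0$. Since $T_2^N=0$, it has dimension at most $Nm\leq2D^3$. Let $T$ be the restriction of $T_2$ to $H$. It is nilpotent and $M$-polynomially bounded.

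Define contractions $V,V':\C^m\to H$ by $V\xi=\iota\xi\otimes y$, and by letting $V'\xi$ be the orthogonal projection of $\iota'\xi\otimes y$ onto $H$. Then
$$V'^*T^kV=\beta^{s-1}(1-k/N)_+\Phi(z^k).$$

Write $G=\sum_kG_kz^k$. Cauchy's estimate gives $\|G_k\|\leq(1+1/D)^{-k}$. Put $P=\sum_{k<N}G_k^tz^k$, where $t$ denotes transposition. Transposition is isometric on $\M_m$, so
$$\|P\|_\infty\leq1+\sum_{k\geq N}(1+1/D)^{-k}\leq1+(D+1)4^{-D}\leq2.$$
The unit vector $\Omega=m^{-1/2}\sum_ae_a\otimes e_a$ satisfies $\langle(x^t\otimes x')\Omega,\Omega\rangle=\tau(x'x)$ for $x,x'\in\M_m$. Testing $P(T)$ on $(1\otimes V)\Omega$ and $(1\otimes V')\Omega$, we get
$$\|P(T)\|\geq\beta^{s-1}\Big|\sum_k(1-k/N)_+\,\tau\big(\Phi(z^k)G_k\big)\Big|.$$
The sum differs from $\langle\Phi,G\rangle=\sum_k\tau(\Phi(z^k)G_k)$ by at most
$$\sum_k\frac kN(1+1/D)^{-k}=\frac{D(D+1)}N\leq1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
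Take $c=c_1/24$ and $\beta=1-1/M$. If $c_M^{\log^*n}\log n\leq1$, the choice $T=0$, $P=1$ works. This covers $n<16$.

For $n\geq16$, let $D\geq2$ be the largest integer with $2D^3\leq n$. Then $n<2(D+1)^3\leq D^6$. Corollary \ref{iterate} gives a system of size $D$ and rank at most $(\log n)^9$, whose length $s$ and gain $\gamma$ satisfy
$$\frac{\beta^s\gamma}4\geq\frac1{24}(c_1\beta^2)^{\log^*n}\log n\geq c_M^{\,\log^*n}\log n.$$
If $\gamma<2$, we are again in the trivial case. If $\gamma\geq2$, take $T$ and $P$ from Lemma \ref{finite} and replace $P$ by $P/2$. Then
$$\|P\|_\infty\leq1,\qquad\|P(T)\|\geq\frac{\beta^{s-1}(\gamma-1)}2\geq\frac{\beta^s\gamma}4.$$
Finally, add a zero direct summand to $T$ to make its dimension equal to $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}]
The lower bound follows from Theorem \ref{theorem1} and (\ref{vN}). The upper bound is Bourgain's estimate (\ref{Bourgain}). The last assertion holds because $\log^*n=o(\log\log n)$.
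\end{proof}

\begin{remark}
A single application of Proposition \ref{step} to (\ref{base}) gives a system of size $R^{6R}$, length $4$ and gain at least $c_0R/2$. So the bound $\Sim(n,M)\geq c(M)\log n/\log\log n$ for large $n$ needs no iteration. In that step $v$ is completely contractive, and $\|X\|,\|Y\|\leq C\sqrt R$ by (\ref{flat}) and (\ref{eval}). Hence $\delta$ and $\delta'$ have completely bounded norms at most $C\sqrt R$. The gain of order $R$ is obtained only by using the two together.
\end{remark}

Each of the at most $\log^*n$ steps in the proof loses a constant factor. This is the only source of the remaining gap in Theorem \ref{theorem2}.

\medskip

{\bf Question}: Is there an $M$ for which $\Sim(n,M)\geq c\log n$ for all $n$, or is $\Sim(n,M)=o(\log n)$ for every fixed $M$?

\begin{thebibliography}{NPTV02}

\bibitem[Bo86]{Bo86} J. Bourgain, \emph{On the similarity problem for polynomially bounded operators on Hilbert space}, Israel J. Math. 54 (1986), 227--241.

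\bibitem[CHLM]{CHLM} C. Y. Chuah, Y. Han, Z. Liu and T. Mei, \emph{Paley's inequality for nonabelian groups}, arXiv preprint, May 2021.

\bibitem[DP97]{DP97} K. R. Davidson and V. I. Paulsen, \emph{Polynomially bounded operators}, J. Reine Angew. Math. 487 (1997), 153--170.

\bibitem[Ha70]{Ha70} P. R. Halmos, \emph{Ten problems in Hilbert space}, Bull. Amer. Math. Soc. 76 (1970), 887--933.

\bibitem[HLSW]{HLSW} P. Hayden, D. Leung, P. W. Shor and A. Winter, \emph{Randomizing quantum states: constructions and applications}, Comm. Math. Phys. 250 (2004), 371--391.

\bibitem[Le01]{Le01} M. Ledoux, \emph{The concentration of measure phenomenon}, Math. Surveys Monogr. 89, Amer. Math. Soc., 2001.

\bibitem[LP91]{LP91} F. Lust-Piquard and G. Pisier, \emph{Non commutative Khintchine and Paley inequalities}, Ark. Mat. 29 (1991), 241--260.

\bibitem[NPTV02]{NPTV02} F. Nazarov, G. Pisier, S. Treil and A. Volberg, \emph{Sharp estimates in vector Carleson imbedding theorem and for vector paraproducts}, J. Reine Angew. Math. 542 (2002), 147--171.

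\bibitem[Pa84]{Pa84} V. I. Paulsen, \emph{Every completely polynomially bounded operator is similar to a contraction}, J. Funct. Anal. 55 (1984), 1--17.

\bibitem[Pi97]{Pi97} G. Pisier, \emph{A polynomially bounded operator on Hilbert space which is not similar to a contraction}, J. Amer. Math. Soc. 10 (1997), 351--369.

\bibitem[Vo98]{Vo98} D. Voiculescu, \emph{A strengthened asymptotic freeness result for random matrices with applications to free entropy}, Internat. Math. Res. Notices (1998), no. 1, 41--63.

\end{thebibliography}

\end{document}
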